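\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theo]{Remarks}
\newtheorem{notas}[theo]{Notations}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ind}{ind}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QZ}{{\mathbf Q/\mathbf Z}}
\newcommand{\Fp}{{\mathbf F}_p}
\newcommand{\Fq}{{\mathbf F}_q}
\newcommand{\nr}{_{\mathrm{nr}}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[A Torelli theorem for Noether's problem]{The index of unramified
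Brauer classes\\ and a Torelli theorem for Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group and let $\CC(G)$ be the field of invariant
rational functions on its regular representation. Noether's problem asks
whether this field is rational. We show that it may, on the contrary,
remember the group. For almost all special $p$-groups $G$ in a wide range
of parameters, an arbitrary finite group $H$ satisfies
$\CC(H)\simeq\CC(G)$ if and only if it has the same order as $G$ and is
isoclinic to it. Moreover no smaller group has a stably isomorphic field.
The groups of order $p^n$ thus give at least $p^{n^3/27-O(n^2)}$ fields
which are pairwise not stably isomorphic, and which may be chosen with the
same unramified cohomology groups in degrees $2$ and $3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

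Let a finite group $G$ act on its regular representation over $\CC$, and
let $\CC(G)$ be the field of invariant rational functions. Noether asked
whether this field is rational. It is so for abelian groups and, by a
recent theorem of Scavia, Tschinkel and Zhang \cite{STZ}, for alternating
groups. Saltman \cite{Sa1} obtained the first counterexample by means of
the unramified Brauer group, which Bogomolov \cite{Bo} then computed in
terms of the cohomology of $G$. For groups of odd order Peyre \cite{Pe}
did the same in degree three, and found non-rational fields with trivial
unramified Brauer group. Jezernik and S\'anchez \cite{JS} showed that, on a
logarithmic scale, most $p$-groups are counterexamples.

Since these fields are not all rational, one would like to classify them.
When are $\CC(G)$ and $\CC(H)$ isomorphic, or stably isomorphic? Bogomolov
and B\"ohning \cite{BB} proved that isoclinic groups have stably isomorphic
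fields, which answered a question of Hoshi, Kang and Kunyavski\u\i\
\cite{HKK} and extended a result of Moravec \cite{Mo}. Hoshi \cite{Ho}
found further coincidences among groups of order $128$. In the opposite
direction, the only method known to us in the literature is to compare the
unramified cohomology groups. As abstract groups these carry little
information, and already in \cite{Ho} two fields with the same unramified
Brauer group could not be told apart.

The purpose of this paper is to prove a converse to the theorem of
Bogomolov and B\"ohning. We consider central extensions $G$ of $\Fp^d$ by
$\Fp^m$, the class of groups from which the examples of Saltman and Peyre
are taken. For almost all of them, with $m$ between about $2d$ and
$d^2/1000$, we show that $\CC(G)$ determines $G$ up to isoclinism
\emph{among all finite groups}. We also show that $G$ is, up to isoclinism,
the unique smallest group in its stable class. If the second group is
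assumed to be a general extension of the same kind, the upper bound on $m$
may be almost entirely removed.

The invariant we use is the unramified Brauer group together with the
Schur index of its elements. The index of a class coming from
$H^2(G,\QZ)$ is computed by projective representations; this goes back to
Merkurjev \cite{Me} (see also \cite[\S4]{KM}). For our groups the classes
of index $p$ are the points of a Grassmannian. The underlying vector space
can be recovered from them as in Chow's theorem \cite{Ch}, much as
projective geometry is used in the reconstruction theorem of Bogomolov and
Tschinkel \cite{BT}. The main difficulty is that nothing is assumed about
the second group $H$. A class of index $p$ on $H$ need not be a cup-product
of characters, and when it is, these characters need not depend linearly
on the class. We show that any failure of linearity forces the commutator
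subgroup of $H$ to be too large.

Section \ref{s:def} fixes the notation and section \ref{s:res} contains
the statements. In section \ref{s:proof} we reduce them to a theorem on the
cohomology of $p$-groups, which is proved in section \ref{s:index}. Section
\ref{s:ex} gives explicit examples, among them the Sylow $2$-subgroups of
the large Suzuki groups.

\section{Definitions}\label{s:def}

\begin{notas}
We fix a prime $p$, and $\log$ denotes the logarithm to base $p$. If $G$ is
a finite group, $G'$ is its commutator subgroup and $H^i(G)$ stands for
$H^i(G,\QZ)$. We identify $H^2(G)$ with $H^2(G,\CC^*)$. If $U$ is an
$\Fp$-vector space with dual $L$, the commutator pairing identifies
$H^2(U)$ with $\Lambda^2L$.

Isomorphisms of fields are taken over $\CC$. Two fields are \emph{stably
isomorphic} if they become isomorphic after finitely many indeterminates
have been adjoined to each. We shall use the no-name lemma: if $W$ is a
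faithful subrepresentation of a representation $W_1$ of $G$, then
$\CC(W_1)^G$ is purely transcendental over $\CC(W)^G$.

For a function field $F$, let $\Br\nr(F)$ be the group of Brauer classes
which are unramified at all discrete valuations of $F$ trivial on $\CC$. A
purely transcendental extension changes neither this group \cite{CTO} nor
the index of a Brauer class. Let $B_0(G)\subset H^2(G)$ be the group of
classes which vanish on every abelian subgroup generated by two elements.
By \cite[theorem 3.1]{Bo}, for any faithful representation $W$, inflation
gives an isomorphism
\begin{equation}\label{e:bog}
B_0(G)\xrightarrow{\ \sim\ }\Br\nr(\CC(W)^G).
\end{equation}
\end{notas}

\begin{defi}
The \emph{index} $\ind\alpha$ of a class $\alpha\in H^2(G)$ is the greatest
common divisor of the dimensions of the projective representations of $G$
of class $\alpha$.
\end{defi}

If $G$ is a $p$-group, these are representations of a central extension
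which is again a finite $p$-group. The irreducible ones are therefore
monomial, and in that case
\begin{equation}\label{e:mon}
\ind\alpha=\min\{\,[G:Q]\ :\ Q\subset G,\ \alpha_{|Q}=0\,\}.
\end{equation}

Recall that two groups are \emph{isoclinic} if there are isomorphisms
between their quotients by the centre and between their commutator
subgroups which are compatible with the commutator maps.

\begin{defi}\label{d:ext}
An \emph{extension of type $(d,m)$} is a central extension
\[0\to V\to G\to U\to0\]
with $G'=V$, where $U$ and $V$ are $\Fp$-vector spaces of dimensions $d$
and $m\geq1$. Let $L$ be the dual of $U$. The commutator gives a surjection
$\gamma:\Lambda^2U\to V$. We denote by $K\subset\Lambda^2L$ the image of
the dual map and put $B=\Lambda^2L/K$. Every $m$-dimensional subspace of
$\Lambda^2L$ arises in this way.

The \emph{length} $\rho(\omega)$ of $\omega\in\Lambda^2L$ is half its rank,
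that is, the least number of decomposable bivectors with sum $\omega$. The
length $\rho(b)$ of $b\in B$ is the least length of a representative. We put
\[\delta=\delta(G)=\min\{\,\rho(\kappa)\ :\ \kappa\in K,\ \kappa\neq0\,\}.\]
We call $G$ \emph{anisotropic} if $\gamma(u\wedge u')\neq0$ whenever $u$
and $u'$ are linearly independent.
\end{defi}

The number $p^\delta$ is the least degree of a non-linear irreducible
character of $G$. An anisotropic extension has centre $V$, so it is a
special $p$-group. Two anisotropic extensions are isoclinic if and only if
their pairs $(L,K)$ are isomorphic.

\section{Recovering a group from its field of invariants}\label{s:res}

Our main result is the following.

\begin{theo}\label{t:main}
Let $G$ be an anisotropic extension of type $(d,m)$ such that
\[\delta(G)\geq d/5\quad\text{and}\quad d+m\leq d^2/1000,\]
and let $H$ be any finite group.

{\rm(a)} If $\CC(H)$ is stably isomorphic to $\CC(G)$, then $|G|$ divides
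$|H|$. If moreover $|H|=|G|$, then $H$ is isoclinic to $G$.

{\rm(b)} The fields $\CC(H)$ and $\CC(G)$ are isomorphic if and only if $H$
has the same order as $G$ and is isoclinic to $G$.
\end{theo}

When both groups are of the same kind, much weaker hypotheses suffice.

\begin{theo}\label{t:pair}
Let $G_1$ and $G_2$ be anisotropic extensions, of any types, with
$\delta(G_1)\geq4$ and $\delta(G_2)\geq4$. Then $\CC(G_1)$ and $\CC(G_2)$
are stably isomorphic if and only if $G_1$ and $G_2$ are isoclinic, and in
that case they are isomorphic.
\end{theo}

\begin{cor}\label{c:count}
{\rm(a)} Assume $d+m\leq d^2/1000$. Among the $m$-dimensional subspaces $K$
of $\Lambda^2L$, the proportion of those for which the hypotheses of
theorem \ref{t:main} fail is at most
\[3p^{2d-4-m}+p^{-d^2/20}.\]

{\rm(b)} Among all subspaces $K$ of $\Lambda^2L$, the proportion of those
for which the hypotheses of theorem \ref{t:pair} hold tends to $1$ as $d$
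tends to infinity.

{\rm(c)} There are at least $p^{n^3/27-O(n^2)}$ groups $G$ of order $p^n$
whose fields $\CC(G)$ are pairwise not stably isomorphic. They may be
chosen so that these fields all have the same unramified cohomology groups
with coefficients in $\QZ$ in degrees $2$ and $3$.
\end{cor}

\begin{rems}
(i) The condition on the order in theorem \ref{t:main}(a) is necessary:
$G$ may be multiplied by any group whose field of invariants is rational.
Part (b) shows that isomorphism cannot replace isoclinism. For odd $p$,
however, each pair $(L,K)$ comes from exactly one group of exponent $p$, so
among groups of exponent $p$ the field determines $G$ up to isomorphism.

(ii) By extension of scalars, theorem \ref{t:main}(a) and corollary
\ref{c:count}(c), apart from its last sentence, also hold for the fields of
invariants over $\mathbf Q$ considered by Noether.

(iii) By Higman and Sims \cite{Hi1,Si}, there are $p^{2n^3/27+O(n^{8/3})}$
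groups of order $p^n$. The logarithm of the number of stable classes
therefore has order of magnitude exactly $n^3$. We do not determine the
constant. The extensions which give Higman's lower bound have $m$ close to
$d/2$. They are never anisotropic, and our method does not apply to them.

(iv) We have not tried to optimise the constants $5$ and $1000$.
\end{rems}

\section{Proof of the main theorem}\label{s:proof}

We begin with the computation of the index. It is essentially contained in
\cite{Me} and \cite[\S4]{KM}, and we include a short proof.

\begin{prop}\label{p:ind}
Let $W$ be a faithful representation of a finite group $G$ and let
$F=\CC(W)^G$. For any $\alpha\in H^2(G)$, the image $\alpha_F$ of $\alpha$
in $\Br(F)$ has index $\ind\alpha$.
\end{prop}

\begin{proof}
Fix a cocycle representing $\alpha$ and form the crossed product
$\mathcal A=\bigoplus_{g\in G}\CC[W]e_g$. Its localisation
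$\bigoplus_g\CC(W)e_g$ represents $\alpha_F$, and its simple module has
dimension $\ind\alpha_F$ over $\CC(W)$. If $N$ is a projective
representation with the given cocycle, then $\CC[W]\otimes N$ is an
$\mathcal A$-module. Hence $\ind\alpha_F$ divides $\ind\alpha$.

Conversely, choose a finitely generated $\mathcal A$-module $M$ of rank
$\ind\alpha_F$ over $\CC[W]$. Every finitely generated $\mathcal A$-module
is a quotient of some $\CC[W]\otimes N$. By the syzygy theorem, $M$ has a
finite resolution by $\mathcal A$-modules which are finitely generated and
projective over $\CC[W]$. The fibre of such a module at the origin is a
projective representation of class $\alpha$, so its rank is divisible by
$\ind\alpha$. The same is then true of the rank of $M$.
\end{proof}

\begin{cor}\label{c:inv}
If $\CC(G)$ and $\CC(H)$ are stably isomorphic, there is an isomorphism
$B_0(G)\to B_0(H)$ which preserves the index. If $P$ is a Sylow
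$p$-subgroup of $H$, restriction to $P$ preserves the index of the classes
of $p$-power order in $H^2(H)$.
\end{cor}

\begin{proof}
The first assertion follows from \eqref{e:bog} and proposition
\ref{p:ind}. For the second, the index of a Brauer class of $p$-power order
is not changed by the extension $\CC(W)^P/\CC(W)^H$, whose degree is prime
to $p$.
\end{proof}

\begin{prop}\label{p:B}
If $G$ is an anisotropic extension, inflation from $U$ induces an
isomorphism $B\to B_0(G)$, and the image of $b\in B$ has index
$p^{\rho(b)}$.
\end{prop}

\begin{proof}
The description of $B_0(G)$ is a special case of \cite[lemma 5.1]{Bo}; we
recall the argument. An abelian subgroup of $G$ has cyclic image in $U$, so
inflated classes lie in $B_0(G)$. Conversely, let $\widetilde G$ be the
extension of $G$ by $\CC^*$ defined by a class in $B_0(G)$. Commuting
elements of $G$ have commuting lifts, so the inverse image of $V$ is
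central. As $\CC^*$ is divisible, this inverse image is a product
$\CC^*\times V_1$, and $\widetilde G$ is the pull-back of the extension
$\widetilde G/V_1$ of $U$.

Now let $\alpha$ be the inflation of $\omega\in\Lambda^2L$, and represent
it by a normalised cocycle inflated from $U$. In an irreducible projective
representation with this cocycle, $V$ acts linearly and commutes with all
the operators. It therefore acts by a character, which corresponds to an
element $\kappa$ of $K$. Every $\kappa$ occurs, as one sees on the twisted
regular representation. We obtain an irreducible projective representation
of $U$ with commutator form $\omega+\kappa$, and its dimension is
$p^{\rho(\omega+\kappa)}$. This gives the index. In particular $\alpha=0$
if and only if $\omega\in K$.
\end{proof}

For a non-zero $x\in L$, let $S_x$ be the image of $x\wedge L$ in $B$. We
call it the \emph{star} of $x$. It depends only on the line spanned by $x$.

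\begin{lemma}\label{l:star}
Assume that $\delta\geq4$.

{\rm(i)} Each star has dimension $d-1$. If $x$ and $y$ are independent,
$S_x\cap S_y$ is the line spanned by the class of $x\wedge y$.

{\rm(ii)} A subspace of $B$ of dimension at least $4$, all of whose
elements have length at most $1$, is contained in exactly one star.

{\rm(iii)} If a linear map $\psi:\Lambda^2L\to B$ satisfies
$\psi(x\wedge L)=S_x$ for all $x\neq0$, then $\Ker\psi=K$.
\end{lemma}

\begin{proof}
Since $\delta\geq4$, a linear relation in $B$ between at most three
decomposable bivectors already holds in $\Lambda^2L$. This gives (i). It
also shows that a subspace as in (ii) lifts to a subspace of $\Lambda^2L$
consisting of decomposable bivectors. The corresponding planes meet
pairwise, so they have a common line or lie in a space of dimension $3$.
The second case is excluded by the dimension, whence (ii).

In (iii), $\psi$ is injective on each $x\wedge L$. By (i), $\psi(x\wedge y)$
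is a non-zero multiple of the class of $x\wedge y$. Two injective linear
maps which are proportional on each vector are proportional. So $\psi$ is a
multiple of the projection on each $x\wedge L$. Any two of these spaces
meet, so the factor does not depend on $x$.
\end{proof}

The next statement is the theorem of Bogomolov and B\"ohning \cite{BB} for
our groups. We follow their argument and keep track of dimensions.

\begin{prop}\label{p:conv}
If two extensions $G_1$ and $G_2$ have the same pair $(L,K)$, then
$\CC(G_1)$ and $\CC(G_2)$ are isomorphic.
\end{prop}

\begin{proof}
A basis of $K$ embeds $V$ in the torus $T=(\CC^*)^m$. The groups
$(G_j\times T)/V$ are central extensions of $U$ by $T$ with the same
commutator pairing. As $T$ is divisible, they may be identified with a
single group $\widehat G$. Let $W$ be the sum of $d$ characters of $U$
forming a basis of $L$ and, for each $i\leq m$, of an irreducible
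representation of $\widehat G$ on which $T$ acts by its $i$-th coordinate.

The group $\widehat G$ acts generically freely on $W$, and $G_j$ is normal
in it with quotient the torus $T/V$. By Hilbert's theorem 90,
$\CC(W)^{G_j}$ is purely transcendental over $\CC(W)^{\widehat G}$. Since
$\widehat G=G_jT$, the summands of $W$ are irreducible for $G_j$. They are
pairwise non-isomorphic, so $W$ embeds in the regular representation of
$G_j$. By the no-name lemma both fields $\CC(G_j)$ are purely
transcendental over $\CC(W)^{\widehat G}$, and they have the same
transcendence degree.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:pair}]
We use the subscripts $1$ and $2$ for the data attached to the two groups.
Note that $d_j\geq2\delta(G_j)\geq8$. Suppose the fields are stably
isomorphic. By corollary \ref{c:inv} and proposition \ref{p:B}, there is an
isomorphism $\theta:B_1\to B_2$ preserving the length. By lemma
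\ref{l:star}(ii), applied to $\theta$ and to its inverse, we have $d_1=d_2$
and $\theta$ induces a bijection between the stars.

Three distinct stars $S_x,S_y,S_z$ have a common non-zero element if and
only if $x,y,z$ lie in a plane. By the fundamental theorem of projective
geometry, there is thus a linear isomorphism $g:L_1\to L_2$ with
$\theta(S_x)=S_{g(x)}$. Lemma \ref{l:star}(iii), applied to the composite
\[\Lambda^2L_1\xrightarrow{\Lambda^2g}\Lambda^2L_2\longrightarrow B_2
\xrightarrow{\theta^{-1}}B_1,\]
shows that $\Lambda^2g(K_1)=K_2$. The converse is proposition \ref{p:conv}.
\end{proof}

\begin{proof}[Proof of theorem \ref{t:main}]
Suppose that $\CC(H)$ is stably isomorphic to $\CC(G)$, and let $P$ be a
Sylow $p$-subgroup of $H$. Corollary \ref{c:inv} and proposition \ref{p:B}
give a homomorphism $\theta:B\to H^2(P)$ with $\ind\theta(b)=p^{\rho(b)}$
for all $b$. By theorem \ref{t:key} below, either $|P|>|G|$, or $P$ is an
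extension of type $(d,m)$ isoclinic to $G$. This proves (a).

The transcendence degree of $\CC(H)$ is $|H|$, so (a) implies the direct
part of (b). Conversely, let $H$ be isoclinic to $G$ and of the same order.
Then $H'$ is central, and comparing orders we see that it is the whole
centre. So $H$ is an extension with the same pair $(L,K)$, and proposition
\ref{p:conv} applies.
\end{proof}

\begin{proof}[Proof of corollary \ref{c:count}]
Put $N=\binom d2$ and choose $K$ uniformly among the subspaces of dimension
$m$. There are fewer than $3p^{2d-4}$ planes in $U$, and each is killed by
$K$ with probability at most $p^{-m}$. There are at most $p^{2rd}$ elements
of length at most $r$ in $\Lambda^2L$, and each non-zero one lies in $K$
with probability at most $p^{m-N}$. So the probability that $G$ is not
anisotropic or that $\delta\leq r$ is at most
\[3p^{2d-4-m}+p^{2rd+m-N}.\]
Taking $r=d/5$ gives (a). The number of subspaces of dimension $m$ lies
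between $p^{m(N-m)}$ and $4p^{m(N-m)}$, so almost all subspaces satisfy
$3d\leq m\leq N-7d$. Taking $r=3$ gives (b).

For (c), let $n$ be large, $d=\lfloor n/3\rfloor$ and $m=n-d\geq2d$. By
(a), at least half of the subspaces $K$ satisfy the hypotheses of theorem
\ref{t:main}. They form at least
\[\tfrac12\,p^{m(N-m)-d^2}=p^{n^3/27-O(n^2)}\]
orbits under $\mathrm{GL}(L)$, and distinct orbits give fields which are
not stably isomorphic. All these fields have unramified Brauer group
$(\ZZ/p)^{N-m}$.

By a theorem of Saltman \cite{Sa2} (see \cite{Pe}), the group
$H^3\nr(\CC(G),\QZ)$ is contained in the image of $H^3(G)$. The latter
group is killed by $p^n$. Its rank is at most
$\dim H^3(G,\Fp)\leq\binom{n+2}3$, by the Hochschild--Serre spectral
sequence. Hence $H^3\nr(\CC(G),\QZ)$ has only $p^{O(n\log n)}$ possible
isomorphism types, and we keep the most frequent one.
\end{proof}

\section{Classes of index $p$ in the cohomology of a $p$-group}
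\label{s:index}

\subsection{The setting}
Let $P$ be a finite $p$-group and put $E=\Hom(P,\Fp)$. For a subspace $A$
of $E$, let $P_A$ be the intersection of the kernels of its elements. It
contains $P'$, and $P/P_A$ is the dual of $A$. We put
\[\Br(A)=\Ker\bigl(H^2(P)\to H^2(P_A)\bigr).\]
When $A$ is spanned by a non-zero $\chi$, we write $\chi$ in place of $A$
in this and the following notations. By \eqref{e:mon}, the classes in
$\Br(A)$ have index at most $p^{\dim A}$, and each class of index $p$ lies
in some $\Br(\chi)$.

Let $T_A$ be the $P$-module of functions $P/P_A\to\QZ$ modulo constants,
and let $M_A=H^1(P,T_A)$. By Shapiro's lemma we have an exact sequence
\[H^1(P)\to H^1(P_A)\to M_A\xrightarrow{\ \partial\ }H^2(P)\to H^2(P_A).\]
The kernel of $P_A/P_A'\to P/P'$ is $P'/P_A'$. Therefore
\begin{equation}\label{e:M}
\partial(M_A)=\Br(A)\quad\text{and}\quad|\Ker\partial|=|P'/P_A'|.
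\end{equation}
The same argument for the group $P/P_A$ identifies $H^1(P/P_A,T_A)$ with
$H^2(P/P_A)=\Lambda^2A$. The inflation--restriction sequence thus reads
\[0\to\Lambda^2A\to M_A\to\Hom(P_A,T_A),\]
and on $\Lambda^2A$ the map $\partial$ is the inflation
$H^2(P/P_A)\to H^2(P)$. For a non-zero $\chi\in A$, the inclusion
$T_\chi\subset T_A$ gives a map $M_\chi\to M_A$ compatible with $\partial$.

\subsection{The result}
Let $L$ be an $\Fp$-vector space of dimension $d$ and let $K$ be a subspace
of $\Lambda^2L$ of dimension $m\geq1$. We define $B$, $\rho$ and $\delta$
as in definition \ref{d:ext}.

\begin{theo}\label{t:key}
Assume that $\delta\geq d/5$ and $d+m\leq d^2/1000$. Let $P$ be a $p$-group
of order at most $p^{d+m}$, and let $\theta:B\to H^2(P)$ be a homomorphism
such that
\[\ind\theta(b)=p^{\rho(b)}\quad\text{for all }b\in B.\]
Then $P$ is an extension of type $(d,m)$ whose pair is isomorphic to
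$(L,K)$.
\end{theo}

The plan is to show that each star is killed by a single character
$\chi_x$ of $P$, and that $\chi_x$ depends linearly on $x$. We first prove
that each star is spanned by large subspaces, each killed by one character.
We then obtain linearity on a subgroup of small index. Finally we estimate
$|P'|$ to show that this subgroup is the whole of $P$.

\subsection{Technical lemmata}
The first three lemmata hold for any finite $p$-group $P$.

\begin{lemma}\label{l:M}
{\rm(i)} For a non-zero $\chi\in A$, the map $M_\chi\to M_A$ is injective,
and $M_\chi\cap\Lambda^2A=\chi\wedge A$.

{\rm(ii)} If $\chi_1,\dots,\chi_r$ is a basis of $A$, the kernel of the sum
map $\bigoplus M_{\chi_i}\to M_A$ is the kernel of
$\bigoplus\chi_i\wedge A\to\Lambda^2A$. It has order $p^{\binom r2}$, and
its $i$-th projection is $\chi_i\wedge A$.
\end{lemma}

\begin{proof}
Put $Q=P/P_A$. The elements of $M_\chi$ with trivial restriction to $P_A$
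form the group $H^1(Q,T_\chi)$. The map $H^1(Q)\to H^1(P_\chi/P_A)$ is
surjective, so Shapiro's lemma identifies this group with
\[\Ker\bigl(H^2(Q)\to H^2(P_\chi/P_A)\bigr)=\chi\wedge A.\]
Hence it injects into $\Lambda^2A$. Since $T_\chi\to T_A$ is injective, (i)
follows.

The sum map $\bigoplus T_{\chi_i}\to T_A$ is also injective. So if a sum of
elements of the $M_{\chi_i}$ is zero, each term has trivial restriction to
$P_A$ and lies in $\chi_i\wedge A$. The kernel therefore has as a basis the
relations $\chi_i\wedge\chi_j+\chi_j\wedge\chi_i=0$ for $i<j$.
\end{proof}

\begin{lemma}\label{l:ker}
Let $\chi_1,\dots,\chi_r$ be a basis of $A$ and let $Y_i$ be a subgroup of
$\Br(\chi_i)$. The kernel of the sum map $\bigoplus Y_i\to H^2(P)$ has
order at most
\[p^{\binom r2}\,|P'/P_A'|.\]
If equality holds, $\partial$ maps $\chi_i\wedge A$ injectively into $Y_i$
for each $i$.
\end{lemma}

\begin{proof}
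Let $\widetilde Y_i$ be the inverse image of $Y_i$ in $M_{\chi_i}$, and let
$Z$ be the kernel of $\bigoplus\widetilde Y_i\to H^2(P)$. It surjects onto
the kernel in the statement. The sum map sends $Z$ to $\Ker\partial\subset
M_A$, so \eqref{e:M} and lemma \ref{l:M}(ii) give the bound for $|Z|$.

In case of equality, $Z$ injects into $\bigoplus Y_i$, so each map
$\widetilde Y_i\to Y_i$ is injective. Moreover $Z$ contains the whole
kernel of lemma \ref{l:M}(ii), so $\widetilde Y_i$ contains
$\chi_i\wedge A$.
\end{proof}

The next lemma says that if $P'$ is small, a small subgroup of $H^2(P)$
can contain many classes of index $p$ only when many of them are killed by
one character.

\begin{lemma}\label{l:conc}
Let $S$ be a subgroup of $H^2(P)$ and let $X\subset S$ be a set of classes
of index $p$. Let $c\geq1$ and $\tau\geq0$ be real numbers. Assume that
each $\Br(\chi)$ contains at most $c$ elements of $X$, and that
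$|X|\geq2p^{\tau+2}c$. Then
\[\log|S|+\log|P'|\geq\tau(\tau-4)/8.\]
\end{lemma}

\begin{proof}
For each $\alpha\in X$, choose $\chi_\alpha\neq0$ with
$\alpha\in\Br(\chi_\alpha)$, and choose
$\xi_\alpha\in M_{\chi_\alpha}\subset M_E$ with $\partial\xi_\alpha=\alpha$.
By \eqref{e:M}, the $\xi_\alpha$ generate a group of order at most
$|S|\,|P'|$. After discarding at most half of $X$, we may assume that either
all the $\xi_\alpha$ lie in $\Lambda^2E$ or none does.

We shall attach a subspace $\Pi_\alpha\subset E$ to each $\alpha\in X$. To
each $u$ in $P/P_E$, the dual of $E$, we shall attach a homomorphism
$\iota_u$ defined on a subgroup containing the $\xi_\alpha$. They will have
the following properties.
\begin{itemize}
\item[(a)] The $\Pi_\alpha$ all have the same dimension, $1$ or $2$, and
$\alpha\in\Br(\chi)$ for every non-zero $\chi\in\Pi_\alpha$.
\item[(b)] One has $\iota_u(\xi_\alpha)=0$ if and only if $u$ is orthogonal
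to $\Pi_\alpha$.
\item[(c)] The map $\alpha\mapsto\iota_u(\xi_\alpha)$ takes each non-zero
value at most $p^2c$ times.
\end{itemize}

In the first case $\xi_\alpha$ is a non-zero decomposable bivector, by
lemma \ref{l:M}(i). Let $\Pi_\alpha$ be its plane and let
$\iota_u:\Lambda^2E\to E$ be the contraction with $u$. Then (a) and (b) are
clear. Since $\iota_u(\xi_\alpha)\in\Pi_\alpha$, (c) follows from (a).

In the second case let $\Pi_\alpha=\Fp\chi_\alpha$. If $\xi\in M_E$ is
represented by a cocycle $z$, define $\iota_u(\xi)\in\Hom(P',\QZ)$ by
\[\iota_u(\xi)(h)=z(h)(u)-z(h)(0).\]
Fix $\alpha$, write $\chi=\chi_\alpha$, and represent $\xi_\alpha$ by a
cocycle $z:P\to T_\chi$. The restriction of $z$ to $P_\chi$ is a
homomorphism, and $z(ghg^{-1})=g\,z(h)$ for $g\in P$ and $h\in P_\chi$. If
$g\notin P_\chi$, then
\[z(g^p)=(1+g+\dots+g^{p-1})z(g)=0,\]
because the sum of the translates of a function is constant. The group
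$P_E$ is generated by $P'$ and these elements $g^p$. As $z$ is not zero on
$P_E$, it is not zero on $P'$. So $z(P')$ is a non-zero subgroup of
$T_\chi$ stable under translations. If $\chi(u)\neq0$, it contains a
function $f$ with $f(u)\neq f(0)$; otherwise all its elements would be
constant. If $\chi(u)=0$, then $f(u)=f(0)$ for all $f\in T_\chi$. This
proves (b).

The character $\nu=\iota_u(\xi_\alpha)$ is invariant under conjugation by
$P_\chi$ and trivial on $P_\chi'$. Suppose that the same $\nu\neq0$ arises
from two independent characters $\chi_1$ and $\chi_2$. Then $\nu$ is
$P$-invariant. So $(g,h)\mapsto\nu([g,h])$ is a non-zero alternating
bimultiplicative pairing on $P$, and both subgroups $P_{\chi_i}$ are
isotropic. Its radical contains $P_{\chi_1}\cap P_{\chi_2}$, and is equal
to it since the quotient by the radical is not cyclic. The plane spanned by
$\chi_1$ and $\chi_2$ thus depends only on $\nu$. Hence at most $p+1$ lines
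$\Fp\chi_\alpha$ give the value $\nu$, and (c) follows.

We now prove, by induction on $\lceil\sigma\rceil$, that if $\sigma\geq0$
and $X_1\subset X$ has at least $p^{\sigma+2}c$ elements, then the
$\xi_\alpha$ with $\alpha\in X_1$ generate a group of order at least
$p^{\sigma(\sigma-4)/8}$. The case $\sigma=\tau$ gives the lemma.

There is nothing to prove if $\sigma\leq4$, so let $\sigma>4$. By (a), at
least $|X_1|^2/2$ ordered pairs $(\alpha,\beta)$ in $X_1$ satisfy
$\Pi_\alpha\neq\Pi_\beta$. For such a pair, the proportion of the $u$ which
are orthogonal to $\Pi_\alpha$ but not to $\Pi_\beta$ is at least
$1/(2p^2)$. Given $u$, let $X_2$ be the set of $\alpha\in X_1$ with
$u\perp\Pi_\alpha$ and let $X_3$ be its complement. Averaging, we find a
$u$ with
\[|X_2|\,|X_3|\geq|X_1|^2/(4p^2)\geq p^{-4}|X_1|^2.\]
Both sets then have at least $p^{-4}|X_1|\geq p^{\sigma-2}c$ elements. By
(c), $\iota_u$ takes at least $p^{\sigma-4}$ values on the $\xi_\alpha$
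with $\alpha\in X_3$. By (b), it kills the $\xi_\alpha$ with
$\alpha\in X_2$, which by induction generate a group of order at least
$p^{(\sigma-4)(\sigma-8)/8}$. The two exponents add up to
$\sigma(\sigma-4)/8$.
\end{proof}

\begin{notas}
For the rest of this section we assume the hypotheses of theorem
\ref{t:key}. They imply that $d\geq1000$ and that $\theta$ is injective. We
identify $B$ with its image in $H^2(P)$.

For a non-zero $\chi\in E$, put $Y_\chi=B\cap\Br(\chi)$. We call $\chi$
\emph{large} if $\dim Y_\chi\geq6d/7$. The elements of $Y_\chi$ have length
at most $1$. So, by lemma \ref{l:star}(ii), if $\chi$ is large then
$Y_\chi$ lies in a unique star $S_x$; we say that $\chi$ \emph{lies over}
$x$. We denote by $E_x$ the subspace of $E$ spanned by the large characters
lying over $x$.
\end{notas}

\begin{lemma}\label{l:span}
For every non-zero $x\in L$, one has $S_x\subset\Br(E_x)$.
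\end{lemma}

\begin{proof}
Let $S$ be the subspace of $S_x$ spanned by the $Y_\chi$ with $\chi$ large
and lying over $x$. It is contained in $\Br(E_x)$. Suppose that
$S\neq S_x$, and let $X$ be the complement of $S$ in $S_x$, so that
$|X|\geq p^{d-2}$.

If $\Br(\chi)$ contained more than $p^{6d/7}$ elements of $X$, then $\chi$
would be large. It would lie over $x$ by lemma \ref{l:star}(i), and we
would have $Y_\chi\subset S$, which is absurd. We may therefore apply lemma
\ref{l:conc} to $X\subset S_x$ with $c=p^{6d/7}$ and $\tau=d/7-5$. It gives
\[(d/7-9)^2/8\leq d+(d+m)\leq d^2/500.\]
But $d/7-9>0.133\,d$ since $d\geq1000$, and $0.133^2/8>1/500$.
\end{proof}

\begin{lemma}\label{l:ineq}
Let $R\subset L$ be a subspace of dimension $r$ and let $A\subset E$ be a
subspace.

{\rm(i)} If $r\leq d/10$ and $S_x\subset\Br(A)$ for all non-zero $x\in R$,
then $\dim A\geq r$.

{\rm(ii)} Let $a\geq r/2$ be an integer. If $A$ contains $r+a$ independent
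large characters lying over elements of $R$, then
\[\log|P'/P_A'|\geq a(4d/7-9a/2).\]
\end{lemma}

\begin{proof}
(i) The space $R\wedge L$ contains an element $\omega$ of length $r$. Its
class in $B$ still has length $r$, since otherwise $K$ would contain a
non-zero element of length less than $2r\leq\delta$. This class lies in
$\Br(A)$ and has index $p^r$.

(ii) We may assume that the $k=r+a$ characters $\chi_i$ span $A$. The
$Y_{\chi_i}$ lie in the image of $R\wedge L$, which has dimension at most
$rd$. So the kernel of $\bigoplus Y_{\chi_i}\to B$ has dimension at least
$6kd/7-rd$. By lemma \ref{l:ker},
\[\log|P'/P_A'|\geq 6kd/7-rd-k^2/2=ad-k(d/7+k/2).\]
It remains to use $k\leq3a$.
\end{proof}

We can now make the correspondence $x\mapsto E_x$ linear on a subgroup.

\begin{lemma}\label{l:lin}
There are an integer $a$ with $0\leq a<d/400$, a decomposition
$L=R\oplus L_1$ and a subspace $A\subset E$ such that:

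{\rm(i)} $\dim R\leq\dim A\leq4a$;

{\rm(ii)} $\log|P'/P_A'|\geq a(4d/7-9a/2)$;

{\rm(iii)} $S_x\subset\Br(A)$ for all non-zero $x\in R$;

{\rm(iv)} the map $x\mapsto(E_x+A)/A$ is a collineation from $\PP(L_1)$
onto a projective subspace of $\PP(E/A)$.
\end{lemma}

\begin{proof}
We start from $R=0$ and $A=0$ and repeat the following step as long as
possible. Let $\Sigma$ be a non-empty set of non-zero vectors spanning a
subspace $\Pi\subset L$ with $\dim\Pi\leq2$ and $\Pi\cap R=0$. Put
$E_\Sigma=\sum_{x\in\Sigma}E_x$ and
\[\epsilon=\dim\bigl((E_\Sigma+A)/A\bigr)-\dim\Pi.\]
If $\epsilon\neq0$, replace $R$ by $R+\Pi$ and $A$ by $A+E_\Sigma$. By
lemma \ref{l:span}, property (iii) is preserved. The process stops because
$R$ grows.

At the end, let $L_1$ be a complement of $R$. For non-zero $x\in L_1$ the
space $(E_x+A)/A$ is a line. Independent vectors $x$ and $y$ give distinct
lines, and the vectors of the plane spanned by $x$ and $y$ give lines
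contained in the sum of these two. So the map in (iv) is injective and
sends each projective line into, hence onto, a projective line. This
proves (iv).

Call a step positive or negative according to the sign of $\epsilon$. Let
$a$ be the sum of the $\epsilon$ over the positive steps, and let $a'$ be
the sum of the $|\epsilon|$ over the negative ones. At each positive step,
choose $\dim\Pi+\epsilon$ large characters which lie over elements of
$\Sigma$ and are independent modulo the current $A$. All the characters so
chosen are independent, and the spaces $\Pi$ are in direct sum. There are
at most $a$ positive steps, so lemma \ref{l:ineq}(ii), applied to the sum
of their spaces $\Pi$, gives (ii).

Let $a_0=\lceil d/400\rceil$ and suppose that $a\geq a_0$. Keep only the
first positive steps, up to the one at which the sum of their $\epsilon$
reaches $a_0$. There are at most $a_0$ of them. Since $a_0\leq0.0035\,d$,
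the same lemma gives
\[\log|P'|\geq a_0(4d/7-9a_0/2)\geq(d/400)\cdot0.55\,d>d^2/1000,\]
contrary to the hypothesis on $|P|$. Hence $a<d/400$.

At each stage, $\dim A-\dim R$ is the sum of the $\epsilon$ met so far.
Suppose that this sum becomes negative, and consider the first stage at
which it does. At most $2a+1$ steps have been made, so
$\dim R\leq4a+2\leq d/10$. This contradicts lemma \ref{l:ineq}(i).
Therefore $a'\leq a$, and at the end
\[\dim R\leq\dim A=\dim R+a-a'\leq2(a+a')+a-a'\leq4a.\qedhere\]
\end{proof}

The last lemma shows that the relations in $K$ still account for almost
all of $p^m$ in the commutator subgroup of $P_A$.

\begin{lemma}\label{l:sub}
With the notation of lemma \ref{l:lin}, if $a\geq1$ then
$\log|P_A'|\geq m-48a^2$.
\end{lemma}

\begin{proof}
Put $e=\dim A$. By lemma \ref{l:lin}(i) and (ii) we have $1\leq e\leq4a$,
so $3e<\delta$. Let $\varphi:\Lambda^2L\to H^2(P_A)$ be the projection to
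$B$ followed by restriction. Let $J$ be the set of elements of
$\Ker\varphi$ of length at most $e$. The classes in $\Br(A)$ have index at
most $p^e$, so $\Ker\varphi=K+J$. If $\omega_1,\omega_2\in J$, write
$\omega_1+\omega_2=\kappa+\omega_3$ with $\kappa\in K$ and $\omega_3\in J$.
Then $\rho(\kappa)\leq3e<\delta$, so $\kappa=0$. Thus $J$ is a subspace and
$\Ker\varphi=K\oplus J$.

Put $K_1=\Ker\varphi\cap\Lambda^2L_1$ and $J_1=J\cap\Lambda^2L_1$. The
space $R\wedge L$ is a complement of $\Lambda^2L_1$, and it is contained in
$J$ by lemma \ref{l:lin}(i) and (iii). Hence
\begin{equation}\label{e:K1}
\dim K_1=m+\dim J_1.
\end{equation}

Choose a maximal family of non-zero decomposable elements of $J_1$ whose
planes are in direct sum, and let $R_1$ be the sum of these planes. The sum
of the members of the family lies in $J$, so there are at most $e$ of them
and $r_1=\dim R_1\leq2e$. This is less than $d_1=\dim L_1$, so $L_1$ has a
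basis $x_1,\dots,x_{d_1}$ with no member in $R_1$.

Put $D_i=K_1\cap(x_i\wedge L_1)$. A non-zero element of $D_i$ is
decomposable, hence lies in $J_1$. Its plane contains $x_i$ and meets
$R_1$, by maximality. So $D_i\subset x_i\wedge R_1$. The kernel of
$\bigoplus D_i\to J_1$ therefore embeds in the kernel of
$L_1\otimes R_1\to\Lambda^2L_1$, which has dimension
$r_1(r_1+1)/2\leq3e^2$. Consequently
\begin{equation}\label{e:D}
\sum_i\dim D_i\leq\dim J_1+3e^2.
\end{equation}

Choose $\chi_i\in E_{x_i}$ outside $A$. By lemma \ref{l:lin}(iv), the
restrictions of the $\chi_i$ to $P_A$ are independent. By lemma
\ref{l:span}, the group $Y_i=\varphi(x_i\wedge L_1)$ vanishes on
$P_A\cap\Ker\chi_i=P_{A+E_{x_i}}$. The kernel of
$\bigoplus Y_i\to H^2(P_A)$ has dimension
\[\sum_i(d_1-1-\dim D_i)-\Bigl(\binom{d_1}2-\dim K_1\Bigr)
\geq\binom{d_1}2+m-3e^2,\]
by \eqref{e:K1} and \eqref{e:D}. Lemma \ref{l:ker}, applied to the group
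$P_A$, gives $\log|P_A'|\geq m-3e^2\geq m-48a^2$.
\end{proof}

\subsection{Proof of the result}
Take $a$, $R$, $L_1$ and $A$ as in lemma \ref{l:lin}. By (i) and (iv) of
that lemma,
\[\dim E\geq\dim A+\dim L_1\geq d.\]
Suppose that $a\geq1$. Since $P'\subset P_E$, lemmata \ref{l:lin}(ii) and
\ref{l:sub} give
\[\log|P|\geq\dim E+\log|P'/P_A'|+\log|P_A'|
\geq d+m+a(4d/7-105a/2).\]
As $a<d/400$, the last term is positive, contrary to the hypothesis on
$|P|$.

Hence $a=0$, and $R$ and $A$ are zero. By lemma \ref{l:lin}(iv) and the
fundamental theorem of projective geometry, there is an injective linear
map $g:L\to E$ with $E_x=\Fp g(x)$. By lemma \ref{l:span},
$S_x\subset\Br(g(x))$ for all $x\neq0$.

Put $N=P_{g(L)}$ and let $x_1,\dots,x_d$ be any basis of $L$. The sum map
$\bigoplus S_{x_i}\to B$ is surjective, so its kernel has dimension
\[d(d-1)-\Bigl(\binom d2-m\Bigr)=\binom d2+m.\]
Lemma \ref{l:ker} now gives
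\[p^m\leq|P'/N'|\leq|N|=p^{-d}|P|\leq p^m.\]
So equality holds throughout. It follows that $|P|=p^{d+m}$, that $P'=N$ is
abelian of order $p^m$, and that $g(L)=E$.

By the case of equality in lemma \ref{l:ker}, $\partial$ maps
$g(x_i)\wedge E$ injectively into $S_{x_i}$, hence onto it. Every non-zero
$x$ belongs to a basis, so lemma \ref{l:star}(iii) applies to
$\partial\circ\Lambda^2g$. We find that
\[\Ker\bigl(H^2(P/P')\to H^2(P)\bigr)=\Lambda^2g(K).\]
Transgression identifies this kernel with the group of $P$-invariant
characters of $P'$. It has exponent $p$ and order $p^m=|P'|$, so $P'$ is
central and elementary abelian. Transgression is then, up to sign, the dual
of the commutator map. Thus $P$ is an extension of type $(d,m)$ with pair
$(E,\Lambda^2g(K))$.\qed

\section{A particular case}\label{s:ex}

The hypotheses of theorem \ref{t:main} hold for a classical family of
groups, studied for $p=2$ by Higman \cite{Hi2}.

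\begin{theo}
Let $q=p^d$ with $d\geq2000$, and let $\sigma$ be a generator of
$\Gal(\Fq/\Fp)$. Let $G$ be the set $\Fq\times\Fq$ with the group law
\[(x,z)(y,w)=(x+y,\,z+w+x\sigma(y)).\]
If $H$ is a finite group such that $\CC(H)$ is stably isomorphic to
$\CC(G)$, then $q^2$ divides $|H|$. Moreover $\CC(H)$ is isomorphic to
$\CC(G)$ if and only if $H$ has order $q^2$ and is isoclinic to $G$. In
particular, this holds when $d$ is odd and $G$ is a Sylow $2$-subgroup of
the Suzuki group $\mathrm{Sz}(2^d)$.
\end{theo}

\begin{proof}
The group $G$ is a central extension of $U=\Fq$ by $V=\Fq$ with commutator
map
\[\gamma(x\wedge y)=x\sigma(y)-y\sigma(x).\]
For $x\neq0$ this vanishes only if $y/x$ is fixed by $\sigma$, that is, if
$y\in\Fp x$.

The non-zero linear forms on $V$ are the maps $z\mapsto\Tr(cz)$ with
$c\in\Fq^*$, where $\Tr$ is the trace to $\Fp$. We have
\[\Tr\bigl(c\,\gamma(x\wedge y)\bigr)
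=\Tr\bigl(\sigma(y)\,(cx-\sigma(c)\sigma^2(x))\bigr).\]
The radical of this form is the set of solutions of
$\sigma(c)\sigma^2(x)=cx$. The quotient of two non-zero solutions is fixed
by $\sigma^2$, so the radical has dimension at most $2$. It follows that
$\gamma$ is surjective and that $G$ is an anisotropic extension of type
$(d,d)$, with
\[\delta(G)\geq(d-2)/2\geq d/5.\]
Finally $2d\leq d^2/1000$, and theorem \ref{t:main} applies.

The Sylow $2$-subgroup of $\mathrm{Sz}(2^d)$ is obtained for $p=2$, $d$ odd
and $\sigma(x)=x^{2^{(d+1)/2}}$. This automorphism generates the Galois
group, since its square is the Frobenius automorphism.
\end{proof}

\end{document}
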